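# Frequentist coverage of credible sets for hierarchical Gaussian process priors in general models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Bayesian credible balls for Gaussian process priors whose regularity or scale is learned from the data, in models without conjugacy. For priors of Matérn type, both the hierarchical and the empirical Bayes balls, inflated by a constant, are shown to be honest confidence sets over polished tail parameters. Their size is minimax adaptive, with no logarithmic factor. This holds in every dimension and for every positive smoothness. We then reduce the first order behaviour of credible balls to the white noise model, for arbitrary priors. For smoothness above half the dimension this gives their radius and the error of their centre with exact constants. For a rescaled prior of regularity $\alpha$ and a truth of regularity $\beta$, the coverage passes from zero to one at the inflation factor $\sqrt{\alpha/\beta}$, whatever the model. We apply the results to regression with non-Gaussian errors, density estimation and classification.

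## 1. Introduction

Gaussian process priors are often chosen because the posterior comes with a measure of its own uncertainty. In practice their hyper-parameters are given a prior or are estimated by marginal likelihood, and the likelihood is frequently not Gaussian. It is therefore important to know whether the resulting credible sets contain the true function.

In infinite dimensions this is not automatic [7, 8]. Coverage can be obtained by undersmoothing [11] or by using weak norms [3], but confidence balls cannot be both honest and adaptive over a full smoothness scale [13]. Szabó, van der Vaart and van Zanten [20] introduced the polished tail condition to remove the offending parameters. Under this condition they proved that adaptive credible balls, inflated by a constant, are honest in the white noise model. Gaussian regression is treated in [16, 18], and negative results for squared exponential priors are given in [10]. These papers rely on the explicit form of the posterior.

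Much less is known without conjugacy. Rousseau and Szabo [15] obtained a general theory for sieve priors. It needs an inflation of order $\sqrt{\log n}$ and, in the examples, smoothness above $1/2$. They left open the case of continuous hyper-parameters, in particular hierarchical Gaussian processes. For such priors [14] gives contraction rates, but no lower bound on the posterior spread. Gaussian approximations of the posterior give coverage for deterministically tuned priors in exponential family models [17, 19]. The paper [19] also indicates a uniform version over families of priors, and most of its results require an effective dimension $o(n^{1/3})$.

We solve the problem left open in [15], in two steps.

First, Theorem 1 gives honest coverage with constant inflation and minimax size, under three simple conditions on the model. The log-likelihood need not be concave, and any positive smoothness is allowed. This includes the range where asymptotic equivalence with white noise fails [1]. The main ingredient is a lower bound on the posterior spread that holds for every data set.

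Second, Theorems 2 and 3 determine the radius and the error to first order. Theorem 2 reduces this question to white noise for arbitrary priors, and Theorem 3 answers it for general Gaussian families. Corollary 1 then identifies when no inflation is needed.

The second step uses Lindeberg's replacement method for free energies, which comes from spin glasses and information theory [2, 4, 12]. Zou and Reeves [23] have recently developed related Gaussian comparisons for high-dimensional posteriors. We claim no novelty for the replacement argument itself. We use it, on all scales at once, for pairs of posterior draws.

### 1.1. Setup and notations

We observe an i.i.d. sample $\mathbf X=(X_1,\dots,X_n)$ from $p_{f_0}$, where $p_f$, $f\in C([0,1]^d)$, are positive densities. Write
$$h=f-f_0,\qquad l_f=\log(p_f/p_{f_0}),\qquad \ell_n(f)=\sum_{i=1}^n l_f(X_i),\qquad d_H(f,g)=2\|\sqrt{p_f}-\sqrt{p_g}\|_2 .$$
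The symbols $P$ and $E$ refer to the true distribution. Constants $c,C$ may change between lines. They, and the constants in $\lesssim$ and $\asymp$, do not depend on $n$ or on the hyper-parameter.

Given priors $\Pi_\lambda$, $\lambda\in\Lambda_n$, the hierarchical Bayes method draws $\lambda$ from a hyper-prior $\pi$. We denote the joint prior of $(\lambda,f)$ by $\Pi$. The empirical Bayes method uses $\Pi_{\hat\lambda}(\cdot|\mathbf X)$, where $\hat\lambda$ maximizes $\int e^{\ell_n}d\Pi_\lambda$ over a grid of at most $n^C$ points. In that case $\pi$ denotes the uniform distribution on the grid. Since $\hat\lambda$ has the largest posterior weight,
$$\delta_{\hat\lambda}\otimes\Pi_{\hat\lambda}(\cdot|\mathbf X)\le n^C\,\Pi(\cdot|\mathbf X).\tag{1}$$

For either posterior, let $\sqrt{\hat p}$ be the posterior mean of $\sqrt{p_f}$, and put $d_H(\hat p,f)=2\|\sqrt{\hat p}-\sqrt{p_f}\|_2$. For $\gamma\in(0,1)$ let $r_\gamma$ be the posterior $(1-\gamma)$-quantile of this distance. The inflated credible ball is
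$$\hat C(L)=\{f:\ d_H(\hat p,f)\le Lr_\gamma\}.$$

Let $(\phi_i)$ be a sufficiently regular boundary-corrected orthonormal wavelet basis [6], ordered by level, with the coarsest level rotated so that $\phi_1=1$. Let $P_k$ be the projection on the $\phi_i$ with $i\le k$. Write $g_i=\int g\phi_i$ and $\theta_i=\int f_0\phi_i$, and let
$$b(k)=\sum_{i>k}\theta_i^2,\qquad S^\beta(R)=\Big\{f_0:\ \sum_i i^{2\beta/d}\theta_i^2\le R^2,\ \|f_0\|_\infty\le R\Big\}.$$

## 2. Main results

### 2.1. Honest coverage of hierarchical and empirical Bayes balls

We use the polished tail condition of [20], in the form given in [15].

**Definition 1.** For integers $\rho\ge2$ and $k_0\ge1$, the class $\Theta(\rho,k_0)$ consists of the $f_0$ with $b(\rho k)\le b(k)/2$ for all integers $k\ge k_0$.

Let $\lambda=(\alpha,\sigma,\kappa)$ consist of a regularity $\alpha>0$, a scale $\sigma>0$ and further parameters $\kappa$ in a compact box. Let $\Pi_\lambda$ be a centred Gaussian measure on $C([0,1]^d)$ whose reproducing kernel Hilbert space norm satisfies
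$$\|g\|_\lambda\asymp\sigma^{-1}\|g\|_{H^{\alpha+d/2}} .\tag{2}$$
The main example is the Matérn process, with spectral density $\sigma^2(\kappa^2+|\xi|^2)^{-\alpha-d/2}$ and $\kappa>0$. Gaussian wavelet series and integrated Brownian motion released at zero are further examples.

With $q=1+2\alpha/d$, define the effective dimension, the bias term and their optimal trade-off by
$$k_\lambda=(n\sigma^2)^{1/q},\qquad B_\lambda=n\sum_i\theta_i^2\min\{1,(i/k_\lambda)^q\},\qquad k_n=\inf_{\lambda\in\Lambda_n}(k_\lambda+B_\lambda).$$
Fix any $\beta_0>0$ and put $\bar k_n=n^{d/(2\beta_0+d)}$.

**H.** The set $\Lambda_n$ is of one of two types.

- (I) *Unknown regularity.* Here $\alpha\in[\beta_0,\bar\beta]$, and $\sigma$ lies in a fixed compact subinterval of $(0,\infty)$.
- (II) *Unknown scale.* Here $\alpha$ is fixed, $\bar\beta:=\alpha+d/2\ge\beta_0$, and $\sigma$ takes all values with $\log^2n\le k_\lambda\le\bar k_n$.

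In the free coordinates among $(\alpha,\log\sigma,\kappa)$, the hyper-prior has density at least $n^{-C}$, or, for empirical Bayes, the grid has mesh at most $1/n$.

On the model we impose the following conditions, uniformly over $\|f_0\|_\infty\le R$.

**A1.** We have $d_H(f,g)\lesssim\|f-g\|_\infty$ for all $f,g$. For each $M$, $\ -El_f+El_f^2\le C_M\|h\|_2^2$ whenever $\|f\|_\infty\le M$.

**A2.** Let $[z]_M$ be the truncation of $z$ to $[-M,M]$. For each $M$ and all $f,g$,
$$\|[f^\circ]_M-[g^\circ]_M\|_2\le C_M\,d_H(f,g).$$
Here $f^\circ=f$, unless $p_f$ is unchanged by adding constants to $f$. In this *invariant case* we normalize $\int f_0=0$, and $f^\circ$ may differ from $f$ by a constant of size at most $\|f\|_\infty$.

**A3.** For all $x$ and all continuous $f,v_1,\dots,v_K$, the map $\xi\mapsto\log p_{f+\sum\xi_iv_i}(x)$ is $C^2$ on $\mathbb R^K$, with Laplacian at least $-C\|\sum_iv_i^2\|_\infty$.

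Condition A1 is of the kind used for contraction rates [21]. Condition A2 is an identifiability requirement, and the truncation allows the link function to saturate. Condition A3 bounds the curvature of the log-likelihood from one side. None of them involves the prior.

**Theorem 1.** *Assume (2), H and A1–A3, and fix $R,\rho,k_0$. There exist constants $L,C$ such that, for every $\gamma\in(0,1)$, both the hierarchical and the empirical Bayes balls satisfy*
$$\inf_{f_0\in S^{\beta_0}(R)\cap\Theta(\rho,k_0)}P\big(f_0\in\hat C(L)\big)\to1,$$
$$\inf_{\beta\in[\beta_0,\bar\beta]}\ \inf_{f_0\in S^{\beta}(R)}P\big(r_\gamma\le Cn^{-\beta/(2\beta+d)}\big)\to1 .$$

The proof is given in Section 5.

### 2.2. Reduction to the white noise model

In this subsection $\Pi$ is an arbitrary prior on pairs $(\lambda,f)$, possibly depending on $n$. In Sections 2.2 and 2.3 we replace $f$ by $f-\int f$ in the invariant case, so that all functions have integral zero. We need a local expansion of a single log-likelihood ratio.

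**A4.** There are an inner product $\langle\cdot,\cdot\rangle$ with norm $\|\cdot\|\asymp\|\cdot\|_2$ and an $\eta_0>0$ such that, for $\|h\|_\infty,\|h'\|_\infty\le\eta_0$,
$$\big|El_f+\tfrac12\|h\|^2\big|+\big|El_fl_{f'}-\langle h,h'\rangle\big|+E|l_f|^3e^{4|l_f|}\lesssim\|h\|_3^3+\|h'\|_3^3 .$$

This is the Fisher inner product at $f_0$. Let $\mathbb H$ be the corresponding Hilbert space, and let $W$ be an isonormal process on $\mathbb H$, independent of $\mathbf X$. The white noise posterior $\Pi^W$ is obtained from $\Pi$ with the log-likelihood $\ell_n^W(f)=\sqrt n\,W(h)-n\|h\|^2/2$. Let $N=n\varepsilon^2\to\infty$ be a deterministic sequence.

**B1.** For some $\eta_n\to0$, the set $U=\{\|h\|_\infty\le\eta_n\}$ satisfies $\Pi^W(U^c)=o_P(1)$, and $\Pi(U^c|\mathbf X)=O_P(n^{-j})$ for every $j$.

**B2.** For some $c_1,M>0$, $\ \int e^{c_1n\|h\|^2}d\Pi^W\le e^{MN}$ with probability tending to one.

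Thus the posterior in the actual model only has to be uniformly consistent, with $\eta_n$ decreasing arbitrarily slowly. We call a sequence of deterministic sets of pairs $((\lambda,f),(\lambda',f'))$ *negligible* if, for some $c>0$, its $\Pi^W\otimes\Pi^W$-mass is at most $e^{-cN}$ with probability tending to one.

**Theorem 2.** *Assume A4, B1 and B2.*

*(i) If $\{\|f-f'\|\le c_2\varepsilon\}$ is negligible for some $c_2>0$, then $P(f_0\in\hat C(L))\to1$ for a large enough constant $L$.*

*(ii) Let $s_\lambda\ge0$ be deterministic numbers and $a_\lambda$ deterministic elements of a Hilbert space, with $s_\lambda+\|a_\lambda\|\lesssim\varepsilon$. Suppose that for each $\delta>0$ the set*
$$\Big\{\big|\|h\|^2-s_\lambda^2-\|a_\lambda\|^2\big|+\big|\langle h,h'\rangle-\langle a_\lambda,a_{\lambda'}\rangle\big|>\delta\varepsilon^2\Big\}\tag{3}$$
*is negligible. Then, with $\bar a$ the mean of $a_\lambda$ under $\Pi(\cdot|\mathbf X)$,*
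$$d_H(\hat p,f_0)=\|\bar a\|+o_P(\varepsilon),\qquad\int\big|d_H^2(\hat p,f)-s_\lambda^2-\|a_\lambda-\bar a\|^2\big|\,d\Pi(\cdot|\mathbf X)=o_P(\varepsilon^2).$$

*If $N/\log n\to\infty$, the same conclusions hold for the empirical Bayes posterior.*

### 2.3. Exact radius and error for Gaussian priors

Now let $\Pi_\lambda$ be any centred Gaussian priors, with covariance operators $K_\lambda$ on $\mathbb H$. Put $S_\lambda=nK_\lambda(1+nK_\lambda)^{-1}$ and
$$s_\lambda^2=\frac{\operatorname{tr}S_\lambda}n,\qquad e_\lambda^2=\|(1-S_\lambda)f_0\|^2+\frac{\operatorname{tr}S_\lambda^2}n,$$
$$2\Phi(\lambda)=\log\det(1+nK_\lambda)-\operatorname{tr}S_\lambda+n\langle f_0,(1-S_\lambda)f_0\rangle .$$
Take $N=n\varepsilon^2=\inf_\lambda\Phi(\lambda)$ and $\Lambda(\delta)=\{\lambda:\Phi(\lambda)\le(1+\delta)N\}$. For empirical Bayes, $\lambda$ ranges over the grid.

**G.** We have $N/\log n\to\infty$ and $\operatorname{tr}S_\lambda\lesssim\Phi(\lambda)$. The hyper-parameters can be partitioned into cells of $\pi$-mass at least $n^{-C}$. On each cell, $K^-\le K_\lambda\le K^+$ for covariance operators with $\operatorname{tr}(K^+-K^-)\le n^{-2}$.

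For a grid the cells are single points. For Matérn priors one takes the infimum and supremum of the spectral densities over polynomially small cells.

**Theorem 3.** *Assume A4, B1 and G, and let $\delta\in(0,1]$. For empirical Bayes, $P(\hat\lambda\in\Lambda(\delta))\to1$ and*
$$r_\gamma=s_{\hat\lambda}+o_P(\varepsilon),\qquad d_H(\hat p,f_0)=e_{\hat\lambda}+o_P(\varepsilon).$$
*For hierarchical Bayes, $\Pi(\lambda\in\Lambda(\delta)|\mathbf X)\to1$ in probability and*
$$r_\gamma\ge\inf_{\Lambda(\delta)}s_\lambda-o_P(\varepsilon),\qquad d_H(\hat p,f_0)\le\sup_{\Lambda(\delta)}e_\lambda+o_P(\varepsilon).$$
*Under (2), H, A1–A4 and G, condition B1 holds for $f_0\in S^{\beta_0}(R)$ whenever $\beta_0>d/2$.*

For a scale family $K_\lambda=\sigma^2K$ the answer is explicit. Define the regularity of $f_0\neq0$ at resolution $u$ by
$$\beta(u)=-\Big(\alpha+\frac d2\Big)\frac{uJ'(u)}{J(u)},\qquad J(u)=\langle f_0,(1+uK)^{-1}f_0\rangle .$$
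If the coefficients of $f_0$ in the eigenbasis of $K$ are $i^{-1/2-\beta/d}$, with $0<\beta<\alpha+d/2$, then $\beta(u)\to\beta$. If $f_0\in H^{\alpha+d/2}$, then $\beta(u)\to\alpha+d/2$ by dominated convergence.

**Corollary 1.** *Assume (2), A1–A4 and H of type (II), with $K_\lambda=\sigma^2K$ and $d/2<\beta_0<\alpha+d/2$. Suppose that the eigenvalues of $K$ satisfy $\mu_i\sim ci^{-q}$. Fix $f_0\ne0$ in $H^{\beta_1}$, for some $\beta_1>\beta_0$.*

*(i) For empirical Bayes,*
$$\frac{r_\gamma^2}{d_H^2(\hat p,f_0)}=\frac{\beta(n\hat\sigma^2)}{\alpha}+o_P(1).$$

*(ii) For both methods, $P(f_0\in\hat C(L))\to1$ if $\liminf_{u\to\infty}\beta(u)>\alpha/L^2$.*

*(iii) For both methods, $P(f_0\in\hat C(L))\to0$ if $\beta(u)\to\beta<\alpha/L^2$.*

Part (i) needs no polished tail condition. By (ii), the ordinary credible ball, with $L=1$, covers every nonzero $f_0\in H^{\alpha+d/2}$ with probability tending to one. Theorems 2 and 3 and Corollary 1 are proved in Appendix B.

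## 3. Application to various models

In the models with covariates, $X=(T,Y)$, and $T$ has a continuous positive density on $[0,1]^d$. The propositions are proved in Appendix A.

### 3.1. Application to regression with non-Gaussian errors

Let $Y=f(T)+\zeta$, where $\zeta$ is independent of $T$ and has a known density $w$.

**Proposition 1.** *Suppose that $\log w$ has bounded second and third derivatives, and that $Ee^{c|(\log w)'(\zeta)|}<\infty$ for some $c>0$. Then A1–A4 hold.*

This covers normal, logistic and Student errors. For Student errors the log-likelihood is not concave.

### 3.2. Application to density estimation

Let $p_f=e^f/\int e^f$ on $[0,1]^d$.

**Proposition 2.** *Conditions A1–A4 hold, with $f^\circ=\log p_f$ and $\|h\|^2=\operatorname{Var}h(X_1)$.*

### 3.3. Application to classification

Let $Y\in\{0,1\}$ with $P(Y=1|T)=\Psi(f(T))$.

**Proposition 3.** *Conditions A1–A4 hold for the logistic and the probit link.*

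Theorem 1 therefore applies in all three models. In each of them the Fisher norm is an $L_2$-norm with a continuous positive weight, up to a rank one term. For the Matérn prior, the condition $\mu_i\sim ci^{-q}$ is then Widom's eigenvalue asymptotics for weighted convolution operators [22], which finite rank perturbations do not affect. So Corollary 1 applies as well.

## 4. Discussion

Theorem 3 explains why Gaussian process priors and sieve priors behave differently. The marginal likelihood balances the bias against $\log\det(1+nK_\lambda)-\operatorname{tr}S_\lambda$, whereas the squared radius is $\operatorname{tr}S_\lambda/n$. With polynomially decaying eigenvalues, the penalty and $\operatorname{tr}S_\lambda$ have the same order. For a $k$-dimensional sieve they are of order $k\log n$ and $k$, which accounts for the inflation found in [15].

Some restrictions remain. The constant $L$ in Theorem 1 depends on the model and on the parameter class, and Corollary 1 shows that inflation cannot always be avoided. The range of the scale in (II) depends on $n$. We obtain exact constants for Matérn priors only when $\beta_0>d/2$, because we verify B1 only there. Finally, the results concern Hellinger balls and say nothing about credible bands.

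## 5. Proof of Theorem 1

The theorem follows from three lemmas, each under its assumptions. The first bounds the posterior spread from below. As in the van Trees inequality, limited curvature forces spread. We need this at an exponential level and for a saturating metric.

**Lemma 1.** *There are $a_0,c_0>0$ with the following property. Let $G=\{f:d_H(f,f_0)\le c_0\}$, let $K\ge1$, and let $B$ be any Hellinger ball of radius $a_0\sigma K^{-\alpha/d}$. Then $\Pi_\lambda(B\cap G)\le e^{-K}$. If $K\ge k_\lambda$, then also $\Pi_\lambda(B\cap G|\mathbf X)\le e^{-K}$, for every data set.*

**Lemma 2.** *There is an $M$ such that, with probability tending to one uniformly over $S^{\beta_0}(R)$,*
$$\Pi\big(k_\lambda+B_\lambda\le Mk_n,\ \ d_H(f,f_0)\le M\sqrt{k_n/n}\ \big|\ \mathbf X\big)\ge1-e^{-k_n}.$$

**Lemma 3.** *For each $M$ there is a $c>0$ such that, for large $n$ and $f_0\in S^{\beta_0}(R)\cap\Theta(\rho,k_0)$, the inequality $B_\lambda\le Mk_n$ implies $k_\lambda\ge ck_n$.*

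**Proof of Theorem 1.** Let $f_0\in S^\beta(R)$. Choose $\lambda$ with $k_\lambda\asymp n^{d/(2\beta+d)}$, taking $\alpha=\beta$ in case (I). Since $q\ge2\beta/d$, we have $B_\lambda\le R^2nk_\lambda^{-2\beta/d}$. Hence, for large $n$,
$$\log^2n\le k_n\lesssim n^{d/(2\beta+d)}.\tag{4}$$
By (1), Lemma 2 also holds for the empirical Bayes posterior, with $n^Ce^{-k_n}$ in place of $e^{-k_n}$. The Hellinger distance is bounded, so Jensen's inequality gives $d_H(\hat p,f_0)\le2M\sqrt{k_n/n}$ with probability tending to one. It follows that $r_\gamma\le3M\sqrt{k_n/n}$, which proves the size statement.

If $f_0$ has a polished tail, Lemmas 2 and 3 show that $k_\lambda\ge ck_n$ and $f\in G$ with posterior probability tending to one. Apply Lemma 1 with $K=k_\lambda$, noting that $\sigma k_\lambda^{-\alpha/d}=\sqrt{k_\lambda/n}$. The ball around $\hat p$ of radius $a_0\sqrt{ck_n/n}$ then has posterior mass tending to zero. So $r_\gamma\ge a_0\sqrt{ck_n/n}$, and $L=2M/(a_0\sqrt c)$ suffices. ∎

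We use the following standard wavelet estimates [5, Chapter 3]. Let $m$ be a fixed integer larger than all values of $s=\alpha+d/2$, and let $\omega_m$ be the $L_2$ modulus of smoothness of order $m$. Then $\|g\|_{H^s}^2\asymp\sum_i i^qg_i^2$, and
$$\Big\|\sum_{k\le i<2k}g_i\phi_i\Big\|_\infty\lesssim\sqrt k\max_{k\le i<2k}|g_i|,\qquad\|P_kg\|_\infty\lesssim\|g\|_\infty,\qquad\|\nabla P_kg\|_\infty\lesssim k^{1/d}\|P_kg\|_\infty .\tag{5}$$
Moreover, for $k$ at least some constant $k_*$,
$$\|g-P_kg\|_2\lesssim\omega_m(g,k^{-1/d}),\qquad\sum_{j\ge0}2^{jq}\,\omega_m(g,2^{-j/d})^2\lesssim\|g\|_{H^s}^2.\tag{6}$$
We write $[q_0,q_1]\subset(1,\infty)$ for the range of $q$.

### 5.1. Proof of Lemma 1

Rounding $K$ up only changes $a_0$, so we may divide $[0,1]^d$ into $K$ equal cubes, which we call cells. Put $\tau=\sigma K^{-\alpha/d}$.

Fix a smooth $\psi$ with values in $[0,1]$ and compact support in $(0,1)^d$. Choose it equal to one on a cube $Q$ and to zero on a translate of $Q$ inside $(0,1)^d$. Let $\psi_i$, $Q_i$ and $Q_i+t$ be the rescaled copies in cell $i$, where $\psi_i$ still has height one. Then
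$$\Big\|\sum_i\xi_i\psi_i\Big\|_{H^s}^2\lesssim K^{2s/d-1}|\xi|^2 .$$
For integer $s$ this follows from the disjoint supports, and for other $s$ by interpolation. By (2), $\|c\tau\sum\xi_i\psi_i\|_\lambda\le|\xi|$ for a small constant $c$. So the covariance of $c\tau\sum\xi_i\psi_i$, with $\xi\sim\mathcal N(0,I_K)$, is dominated by that of $\Pi_\lambda$. We can therefore represent the prior as
$$f=\tilde f+c\tau\sum_{i=1}^K\xi_i\psi_i,\qquad\tilde f\text{ independent of }\xi .$$

*Membership of the ball constrains half of the coordinates.* Fix $f_*\in B\cap G$, and let $f\in B\cap G$. Apply A2 with truncation level $2R+1$. The set where $|f^\circ|$ or $|f_*^\circ|$ exceeds this level has measure at most $Cc_0^2$. Outside it, $f^\circ-f_*^\circ$ has $L_2$-norm at most $Ca_0\tau$. For small $c_0$ and large $C'$, Markov's inequality therefore shows that
$$\{|f^\circ-f_*^\circ|>C'a_0\tau\}$$
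has measure at most $\operatorname{vol}(Q)/8$. In at least $K/2$ cells this set has measure at most $\operatorname{vol}(Q_i)/4$. In such a cell, at least three quarters of the points $x\in Q_i$ satisfy
$$\big|c\tau\xi_i+(\tilde f-f_*)(x)-(\tilde f-f_*)(x+t)\big|\le2C'a_0\tau,$$
because additive constants cancel in the difference. Taking a median over $x\in Q_i$ shows that $\xi_i$ lies in an interval of length $Ca_0$ determined by $\tilde f$ and $f_*$.

*The coordinates have a bounded density.* Fix a set $I$ of $j=\lceil K/2\rceil$ cells. Let $\varrho$ be the conditional posterior density of $\xi_I$, given $\tilde f$ and the other coordinates. If $K\ge k_\lambda$, then $n\tau^2\le K$, so A3 gives $\Delta\log\varrho\ge-CK$. For the prior the same bound holds for every $K$.

For each $z$, the function $\log\varrho(\cdot)+CK|\cdot-z|^2/(2j)$ is therefore subharmonic. Average it over the ball around $z$ of radius $\sqrt j$, which has volume at least one. By Jensen's inequality the average of $\log\varrho$ is at most zero. Hence $\varrho(z)\le e^{CK/2}$.

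A union bound over $I$ now bounds the mass of $B\cap G$ by $2^Ke^{CK/2}(Ca_0)^{K/2}$. This is at most $e^{-K}$ for small $a_0$. ∎

### 5.2. Proof of Lemma 2

*Step 1: sieves and tests.* For $k\ge1$, let $\bar\Pi_k$ have independent centred normal wavelet coefficients with variances $Cn^{-1}\max\{(k/i)^{q_0},(k/i)^{q_1}\}$. By (2), its covariance dominates that of every $\Pi_\lambda$ with $k_\lambda\le k$.

Consider the event that $|f_i|\le n^{-1/2}$ for $i<k$, and that $|f_i|$ is at most $2\sqrt{j+1}$ standard deviations for $2^jk\le i<2^{j+1}k$, $j\ge0$. Its probability is at least
$$\prod_{i<k}c\,(i/k)^{q_1/2}\prod_{j\ge0}\big(1-e^{-2(j+1)}\big)^{2^{j+1}k}\ge e^{-Ck}.$$
On this event $\|f\|_\infty\le C\sqrt{k/n}$, by (5) and $q_0>1$. Anderson's inequality gives
$$\Pi_\lambda\big(\|f\|_\infty\le C\sqrt{k/n}\big)\ge\bar\Pi_k\big(\|f\|_\infty\le C\sqrt{k/n}\big)\ge e^{-Ck},\qquad k_\lambda\le k.\tag{7}$$
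For a large constant $C'$ define
$$F_{\lambda,k}=\big\{f:\ \|f-g\|_\infty\le C'\sqrt{k/n}\ \text{ for some }g\text{ with }\|g\|_\lambda^2\le C'k\big\}.$$
The small ball bound (7) has two standard consequences [21, Theorem 2.1 and its proof]. First, Borell's inequality gives $\Pi_\lambda(F_{\lambda,k}^c)\le e^{-k}$. Second, the corresponding set for $\bar\Pi_k$ is covered by $e^{O(k)}$ uniform balls of radius $O(\sqrt{k/n})$. That set contains every $F_{\lambda,k}$ with $k_\lambda\le k$.

By A1 and [9, Theorem 7.1], there are then a constant $M_0$ and tests $\chi_k$ of $f_0$ against the elements of this set with $d_H(f,f_0)>M_0\sqrt{k/n}$, with both error probabilities at most $e^{-k}$. Put $D_{\lambda,k}=F_{\lambda,k}\cap\{d_H(f,f_0)\le M_0\sqrt{k/n}\}$. By Fubini's theorem,
$$E\Big[(1-\chi_k)\int_{D_{\lambda,k}^c}e^{\ell_n}d\Pi_\lambda\Big]\le2e^{-k},\qquad k_\lambda\le k.\tag{8}$$

*Step 2: the denominator.* Moving $(\alpha,\log\sigma)$ by $O(1/n)$ changes $k_\lambda+B_\lambda$ by a bounded factor. So $\{\lambda:k_\lambda+B_\lambda\le Ck_n\}$ has $\pi$-mass at least $n^{-C}$. For such $\lambda$, the function $g=P_{k_\lambda}f_0$ satisfies $\|g\|_\infty\lesssim1$ and $n\|g-f_0\|_2^2+\|g\|_\lambda^2\lesssim k_n$.

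The Cameron–Martin inequality and (7) now give
$$\Pi\big(\|h\|_\infty\le C,\ n\|h\|_2^2\le Ck_n\big)\ge e^{-Ck_n}.$$
By A1 and [9, Lemma 8.1], $\int e^{\ell_n}d\Pi\ge e^{-C_0k_n}$ with probability $1-O(1/k_n)$, for some constant $C_0$.

*Step 3: excluding rough priors.* Suppose that $k/2<k_\lambda\le k$. Apply the prior bound of Lemma 1 with $K=\delta k_\lambda$. The radius there is $a_0\delta^{-\alpha/d}\sqrt{k_\lambda/n}$, which exceeds $M_0\sqrt{k/n}$ for a small fixed $\delta$. Since $k\lesssim\bar k_n=o(n)$, we have $D_{\lambda,k}\subset G$. Therefore $\Pi_\lambda(D_{\lambda,k})\le e^{-\delta k/2}$.

Let $k^*=C_1k_n$ and $\chi=\sup_{j\ge0}\chi_{2^jk^*}$, so that $E\chi\to0$. Let $D=\{(\lambda,f):k_\lambda\le k^*,\ f\in D_{\lambda,k^*}\}$. For each $\lambda$ use (8), with the smallest $k=2^jk^*\ge k_\lambda$, and for $j\ge1$ use also the preceding bound. This gives
$$E\Big[(1-\chi)\int_{D^c}e^{\ell_n}d\Pi\Big]\le3e^{-\delta k^*/2}.$$
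For large $C_1$, Markov's inequality and Step 2 show that, with probability tending to one,
$$\Pi(D|\mathbf X)\ge1-e^{-k_n}.\tag{9}$$

*Step 4: the bias on $D$.* If $(\lambda,f)\in D$, then by A1 there is a $g$ with $nd_H^2(g,f_0)+\|g\|_\lambda^2\lesssim k_n$. It therefore suffices to prove that, for every $g$,
$$B_\lambda\lesssim nd_H^2(g,f_0)+\|g\|_\lambda^2.\tag{10}$$
The difficulty is that $g$ may have high spikes, which the Hellinger distance barely sees. Finite differences get around this.

Let $v=\min\{|g^\circ-f_0^\circ|,1\}$, so that $\|v\|_2\lesssim d_H(g,f_0)$ by A2. For the difference operator $\Delta_t^m$ of order $m$ and step $t$,
$$|\Delta_t^mf_0(x)|\le|\Delta_t^mg(x)|+C\sum_{j=0}^mv(x+jt).$$
Indeed, if all $v(x+jt)<1$, this is the triangle inequality. Otherwise it holds because the left side is at most $2^mR$. Hence
$$\omega_m(f_0,\cdot)\le\omega_m(g,\cdot)+Cd_H(g,f_0).$$
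The same argument gives $\|f_0\|_2\lesssim\|g\|_2+d_H(g,f_0)$. For this, apply it to $f_0(x)$, or in the invariant case to $f_0(x)-f_0(y)$. With $k=k_\lambda$, (6) now yields
$$\frac{B_\lambda}n\lesssim k^{-q}\|f_0\|_2^2+\sum_{k_*\le2^j\le k}(2^j/k)^q\,b(2^j)\lesssim k^{-q}\|g\|_{H^s}^2+d_H^2(g,f_0).$$
Since $nk^{-q}=\sigma^{-2}$, this is (10). ∎

### 5.3. Proof of Lemma 3

Write $k=k_\lambda$, and let $A$ be a large constant. Lower $\alpha$ in case (I), or raise $\sigma$ in case (II), until reaching $\lambda'$ with $k_{\lambda'}=Ak$. If the boundary of $\Lambda_n$ is reached first, then $Ak\gtrsim\bar k_n\gtrsim k_n$ by (4), and we are done.

Otherwise, let $q'$ be the exponent of $\lambda'$. We claim that
$$n(i/k_{\lambda'})^{q'}\le Ck+A^{-1/q_1}\,n(i/k)^q\qquad\text{for all }i.$$
In case (II) this is immediate. In case (I) the left side equals $i^{q'}/\sigma^2$, which is at most $Ck$ for $i\le k^{1/q_1}$. For larger $i$ we have $i^{q'-q}\le A^{-1/q_1}$, because $k^{q-q'}=A^{q'}\ge A$. This proves the claim.

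Use the claim for $i\le\rho^j\lceil k\rceil$. For the remaining $i$, the polished tail condition gives $nb(\rho^j\lceil k\rceil)\le2^{-j}B_\lambda$. Thus
$$k_n\le k_{\lambda'}+B_{\lambda'}\le(A+C)k+\big(A^{-1/q_1}(2\rho^j)^{q_1}+2^{-j}\big)Mk_n .$$
Choose first $j$ and then $A$ so that the last term is at most $k_n/2$. ∎

## Appendix A. Proofs of the Propositions

### A.1. Proofs of Propositions 1 and 3

Let $\varphi(y,z)$ be the conditional log-density of $Y$ when $f(T)=z$, and let $I(z)$ be its Fisher information. In both models $\partial_z^2\varphi$ is bounded, which gives A3. The function $I$ is bounded, positive and continuous. So the Hellinger distance between the conditional laws at $z$ and $z'$ is at most $C|z-z'|$, which gives the first part of A1.

In regression this distance is at least $c\min\{|z-z'|,1\}$. In classification it is at least $c|\Psi(z)-\Psi(z')|$. Both bounds give A2 with $f^\circ=f$.

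For bounded $h$, Taylor's formula at $f_0(T)$ gives
$$l_f=h(T)\,\partial_z\varphi+\tfrac12h(T)^2\,\partial_z^2\varphi+O(|h(T)|^3).$$
Given $T$, the score $\partial_z\varphi$ has mean zero, variance $I(f_0(T))$ and a uniformly bounded exponential moment. The conditional mean of $\partial_z^2\varphi$ is $-I(f_0(T))$. The rest of A1 follows, and so does A4, with $\langle h,h'\rangle=E[h(T)h'(T)I(f_0(T))]$ and $\eta_0$ small. ∎

### A.2. Proof of Proposition 2

Along the segment from $f$ to $g$, the $L_2$ speed of $2\sqrt p$ is a standard deviation of $f-g$. Hence $d_H(f,g)\le\|f-g\|_\infty$. Condition A2 follows from $|e^{z/2}-e^{z'/2}|\ge c_M|[z]_M-[z']_M|$. The Laplacian in A3 is minus the sum of the variances of the $v_i$ under the current density, so it is at least $-\|\sum v_i^2\|_\infty$.

Finally, with $\tilde h=h-Eh(X_1)$, we have $l_f=\tilde h-\log Ee^{\tilde h(X_1)}$. For bounded $h$,
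$$\log Ee^{\tilde h(X_1)}=\tfrac12\|h\|^2+O(\|h\|_3^3).$$
Since $p_{f_0}$ is bounded above and below, $\|h\|\asymp\|h\|_2$ when $\int h=0$. This gives A4 and the rest of A1. ∎

## Appendix B. Proofs of the remaining results

### B.1. Comparison of marginal likelihoods

Here $m\in\{1,2\}$ is the number of draws. For a finite measure $\nu$ on tuples $(f^1,\dots,f^m)$, let
$$Z(\nu)=\int\exp\Big\{\sum_a\ell_n(f^a)\Big\}\,d\nu,$$
and define $Z^W(\nu)$ in the same way from $\ell_n^W$. Write $x=n\sum_a\|h^a\|^2$.

**Lemma 4.** *Assume A4. Let $\nu$ be concentrated on $\{\max_a\|h^a\|_\infty\le\eta\}$, where $\eta\le\eta_0$. If $C\eta\le\delta\le1\le t$, then with probability at least $1-C/(\delta t)$,*
$$e^{-t}Z^W(e^{-\delta x}\nu)\le Z(\nu)\le e^tZ^W(e^{\delta x}\nu).$$

**Proof.** Suppose first that $\nu\ne0$ is concentrated on $\{x\le v\}$. We show that
$$|E\log Z(\nu)-E\log Z^W(\nu)|\lesssim\eta v,\qquad\operatorname{Var}\log Z(\nu)+\operatorname{Var}\log Z^W(\nu)\lesssim v.\tag{11}$$
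In distribution, $\ell_n^W$ is the sum of $n$ independent copies of $W(h)-\|h\|^2/2$. Replace the terms of $\ell_n$ by these copies one at a time.

At a given step, let $Q$ be the probability measure obtained by tilting $\nu$ with the other $n-1$ terms. Let $Y$ be the term being exchanged, in either version, summed over $a$. It is independent of $Q$. Put $\psi(z)=\log Qe^{zY}$, and let $Q_z\propto e^{zY}Q$. For $z\in[0,1]$, Jensen's inequality and Chebyshev's association inequality give
$$Q_z|Y|^j\le Q\big(|Y|^je^{|Y|}\big)\,Qe^{|Y|}\le Q\big(|Y|^je^{2|Y|}\big).$$
Now $\psi'''(z)$ is the third cumulant of $Y$ under $Q_z$, and $\sum_a\|h^a\|_3^3\lesssim\eta v/n$. By A4, and by Gaussian moment bounds for the other version,
$$E\psi(1)=E\big[QY+\tfrac12QY^2-\tfrac12(QY)^2\big]+O(\eta v/n).$$
Given $Q$, the expectation on the right depends only on the means and mixed second moments of the process $Y$. By A4 these agree for the two versions up to $O(\eta v/n)$. Summing over the $n$ steps proves the first bound in (11).

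Also $E\psi(1)^2\le EQ(Y^2e^{2|Y|})\lesssim v/n$. Since $\psi(1)$ is the change in $\log Z$ caused by adding one observation, the Efron–Stein inequality gives the second bound.

For general $\nu$, let $\nu_0$ be its restriction to $\{x\le1\}$ and $\nu_j$ its restriction to $\{2^{j-1}<x\le2^j\}$. By (11) and Chebyshev's inequality,
$$|\log Z(\nu_j)-\log Z^W(\nu_j)|\le\delta2^{j-1}+t/2$$
for all $j$ with $\nu_j\neq0$, except with probability
$$C\sum_j\frac{2^j}{(\delta2^j+t)^2}\lesssim\frac1{\delta t}.$$
On the $j$th shell, $\delta2^{j-1}+t/2\le\delta x+t$. Exponentiating and summing over $j$ completes the proof. ∎

### B.2. Proof of Theorem 2

All inequalities below hold with probability tending to one. Apply Lemma 4 with $\eta=\eta_n$ and $t=\delta_nN$, where $\delta_n\to0$, $\delta_n\ge C\eta_n$ and $\delta_n^2N\to\infty$. The hyper-parameters are integrated out in forming $\nu$.

By B1, B2 and Markov's inequality, $\Pi^W(U\cap\{n\|h\|^2\le CN\})\ge1/2$. Taking $\nu=1_U\Pi$ gives
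$$Z(\Pi)\ge e^{-o(N)}Z^W(\Pi).\tag{12}$$
Let $A$ be negligible, and take $\nu=1_{A\cap U^2}\,\Pi\otimes\Pi$. Then (12), the Cauchy–Schwarz and Jensen inequalities, and B2 give
$$\Pi(\cdot|\mathbf X)^{\otimes2}(A\cap U^2)\le e^{o(N)}\,(\Pi^W)^{\otimes2}(A)^{1/2}\int e^{2\delta_nn\|h\|^2}d\Pi^W\le e^{-cN}.\tag{13}$$
In the same way, $\int_Ue^{c_1n\|h\|^2/2}\,d\Pi(\cdot|\mathbf X)\le e^{(M+1)N}$.

Put $u=2(\sqrt{p_f}-\sqrt{p_{f_0}})=2\sqrt{p_{f_0}}\,(e^{l_f/2}-1)$. Expanding the exponential and using A4 shows that, on $U^2$,
$$\Big|\int uu'-\langle h,h'\rangle\Big|\lesssim\eta_n\big(\|h\|^2+\|h'\|^2\big).\tag{14}$$
Let $V=U\cap\{\|h\|\le M'\varepsilon\}$, with $M'$ large. The last exponential moment, B1 and the bound $\|u\|_2^2\le8$ give
$$\int_{V^c}\big(\|u\|_2^2+\varepsilon^2\big)\,d\Pi(\cdot|\mathbf X)\le\varepsilon^2\big(e^{-N}+O_P(n^{-j})\big)\qquad\text{for every }j.\tag{15}$$
Let $\bar u$ be the posterior mean of $u$. Then $d_H(\hat p,f_0)=\|\bar u\|_2\lesssim\varepsilon$.

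For (i), consider two points of $V$ in a Hellinger ball of radius $c_2\varepsilon/3$. By (14) they satisfy $\|f-f'\|\le c_2\varepsilon$. By (13) and (15), all such balls have posterior mass $o_P(1)$, uniformly in the centre. So $r_\gamma\ge c_2\varepsilon/3$, and coverage follows.

For (ii), apply (13) to the sets (3). Together with (14) and (15), this shows that
$$\big|\|u\|_2^2-s_\lambda^2-\|a_\lambda\|^2\big|+\Big|\int uu'-\langle a_\lambda,a_{\lambda'}\rangle\Big|$$
has expectation $o_P(\varepsilon^2)$ under two independent posterior draws. Averaging $\int uu'$ over both draws gives $\|\bar u\|_2^2=\|\bar a\|^2+o_P(\varepsilon^2)$. Averaging over one draw and expanding $\|u-\bar u\|_2^2$ gives the second assertion.

For empirical Bayes, (1) multiplies the bounds (13) and (15) by a power of $n$. This is harmless when $N/\log n\to\infty$. ∎

### B.3. Proof of Theorem 3

Let $a_\lambda=((S_\lambda-1)f_0,\ S_\lambda/\sqrt n)$, with the Hilbert–Schmidt norm on the second component. Then $\|a_\lambda\|=e_\lambda$, and G gives $n(s_\lambda^2+e_\lambda^2)\lesssim\Phi(\lambda)$.

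Write formally $y=\sqrt nf_0+W$. Under $\Pi^W$ and given $\lambda$, the element $\sqrt n\,h$ is Gaussian with mean $m_\lambda=S_\lambda y-\sqrt nf_0$ and covariance $S_\lambda$. Moreover,
$$\log Z^W(\Pi_\lambda)=-\Phi(\lambda)+\tfrac12\big(\langle W,S_\lambda W\rangle-\operatorname{tr}S_\lambda\big)+\sqrt n\,W\big((S_\lambda-1)f_0\big).$$
We use Bernstein's inequality for Gaussian quadratic forms. For a trace class operator $A$ of operator norm at most one,
$$P\big(|\langle W,AW\rangle-\operatorname{tr}A+W(v)|>t\big)\lesssim\exp\Big\{-c\min\Big(\frac{t^2}{\|A\|_{HS}^2+\|v\|^2},\,t\Big)\Big\}.\tag{16}$$
Choose one point in each of the at most $n^C$ cells. By (16) and a union bound, there is a $\delta_n\to0$ such that, with probability tending to one, all these points satisfy
$$|\log Z^W(\Pi_\lambda)+\Phi(\lambda)|\le\delta_n\Phi(\lambda),\qquad|\langle m_\lambda,m_{\lambda'}\rangle-n\langle a_\lambda,a_{\lambda'}\rangle|\le\delta_n\big(\Phi(\lambda)+\Phi(\lambda')\big).\tag{17}$$

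We extend (17) to $\pi$-almost all $\lambda,\lambda'$. The map $K\mapsto S$ is operator monotone, so $S^-\le S_\lambda\le S^+$ on each cell. By the resolvent identity, $\Gamma=S^+-S^-$ has trace at most $1/n$. Applying (16) to $n\Gamma$ shows that $\langle y,\Gamma y\rangle=O(1)$ in all cells simultaneously, with probability tending to one. Also
$$0\le(S_\lambda-S^-)^2\le S_\lambda-S^-\le\Gamma,$$
and $\log\det(1+nK_\lambda)$ varies by at most $1/n$ within a cell. So each of $\log Z^W(\Pi_\lambda)$, $\Phi(\lambda)$, $m_\lambda$ and $\sqrt n\,a_\lambda$ varies by $O(1)$ within a cell, which gives the extension.

By (17) and G, the density of $\lambda$ under $\Pi^W$, relative to $\pi$, is at most
$$\exp\{-(1-o(1))\Phi(\lambda)+(1+o(1))N\}.$$
Hence $\{\lambda\notin\Lambda(\delta)\}$ is negligible for each $\delta>0$. For $c_1\le1/4$, the conditional expectation of $e^{c_1n\|h\|^2}$ given $\lambda$ is at most
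$$\exp\{2c_1(\|m_\lambda\|^2+\operatorname{tr}S_\lambda)\}\le e^{Cc_1\Phi(\lambda)}.$$
So B2 holds for small $c_1$.

For $\lambda,\lambda'\in\Lambda(1)$, apply (16) to the two conditional Gaussian posteriors. Outside mass $e^{-cN}$, with $c$ depending on $\delta$, the quantities $n\|h\|^2$ and $n\langle h,h'\rangle$ are within $\delta N/4$ of $\|m_\lambda\|^2+\operatorname{tr}S_\lambda$ and $\langle m_\lambda,m_{\lambda'}\rangle$, respectively. Set $s_\lambda$ and $a_\lambda$ to zero outside $\Lambda(1)$. By (17), the sets (3) are then negligible.

The statements on the location of $\lambda$ now follow from (13), B1 and (1). The statements on radius and error follow from Theorem 2(ii), where $\bar a=a_{\hat\lambda}$ for empirical Bayes.

It remains to verify B1 under the last set of assumptions. By (2) and the min-max principle, the $i$th eigenvalue of $nK_\lambda$ is of order $(k_\lambda/i)^q$. Also
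$$n\langle f_0,(1-S_\lambda)f_0\rangle=\inf_g\big\{n\|g-f_0\|^2+\|g\|_\lambda^2\big\}\asymp B_\lambda .$$
Hence
$$\operatorname{tr}S_\lambda\asymp k_\lambda,\qquad\Phi(\lambda)\asymp k_\lambda+B_\lambda,\qquad N\asymp k_n.\tag{18}$$
Let $k=k^*$ be as in (9), so that $k=o(\sqrt n)$ by (4). For $k_\lambda\le k$ and $f\in F_{\lambda,k}$, summing (5) over dyadic blocks gives
$$\|h-P_kh\|_\infty\le\eta:=C\big(k/\sqrt n+k^{1/2-\beta_0/d}\big)\to0 .$$
Put $v=P_k(f^\circ-f_0^\circ)$. If $\|v\|_\infty\ge4\eta$, the gradient bound in (5) shows that $|f^\circ-f_0^\circ|\ge\|v\|_\infty/4$ on a set of measure at least $c/k$. Then A2 gives
$$\min\{\|v\|_\infty,1\}^2\lesssim k\,d_H^2(f,f_0),$$
which is $O(k^2/n)$ on $D$. Thus $\|h\|_\infty\lesssim\eta$ on $D$, since centring at most doubles the uniform norm. Now (9) gives the condition on $\Pi(\cdot|\mathbf X)$.

The white noise bounds above did not use B1. Together with (18), they give $k_\lambda\le k$ and $\|h\|_2^2\lesssim k/n$ with $\Pi^W$-probability tending to one, when $C_1$ is large. They also give $Z^W(\Pi)\ge e^{-2N}$. Since $\Pi_\lambda(F_{\lambda,k}^c)\le e^{-k}$, Markov's inequality shows that $f\in F_{\lambda,k}$ with $\Pi^W$-probability tending to one. The same deterministic argument then gives $\|h\|_\infty\lesssim\eta$. ∎

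### B.4. Proof of Corollary 1

Condition G follows from (18) and (4), with single points or polynomially short intervals of $\log\sigma$ as cells. So Theorem 3 applies. Write $u=n\sigma^2$ and
$$2\Phi=D(u)+nJ(u),\qquad D(u)=\sum_i\Big[\log(1+u\mu_i)-\frac{u\mu_i}{1+u\mu_i}\Big].$$
Put $V(u)=\operatorname{tr}S_\lambda^2=uD'(u)$. Since $\mu_i\sim ci^{-q}$, comparison with integrals gives, as $u\to\infty$,
$$V(u)\sim c'u^{1/q},\qquad D(u)\sim qV(u),\qquad\operatorname{tr}S_\lambda\sim\frac q{q-1}V(u).$$
With $r(u)=-uJ'(u)/J(u)\in(0,1)$, differentiation gives $\|(1-S_\lambda)f_0\|^2=(1-r(u))J(u)$.

Let $\delta_n\to0$ slowly enough that the conclusions of Theorem 3 hold with $\Lambda(\delta_n)$. On this set $k_\lambda\lesssim N=o(\bar k_n)$, by (4) and $\beta_1>\beta_0$. Also $u\gtrsim n/N$, because $J(u)\gtrsim1/u$. So $\log u$ is at a diverging distance from both ends of its range.

The first two derivatives of $\Phi$ in $\log u$ are $O(\Phi)$. In particular its minima over the grid and over the interval are asymptotically equal. Taylor's formula then shows that the first derivative is $o(N)$ on $\Lambda(\delta_n)$. That is,
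$$V(u)=r(u)\,nJ(u)+o(N).\tag{19}$$
It follows that $ne_\lambda^2=nJ(u)+o(N)$ and $2N=(1+qr(u))\,nJ(u)+o(N)$. Since $qr(u)=2\beta(u)/d$ and $q-1=2\alpha/d$, we obtain, uniformly on $\Lambda(\delta_n)$,
$$\frac{e_\lambda^2}{\varepsilon^2}=\frac{2d}{d+2\beta(u)}+o(1),\qquad\frac{s_\lambda^2}{\varepsilon^2}=\frac{\beta(u)}\alpha\cdot\frac{2d}{d+2\beta(u)}+o(1).$$
Theorem 3 now gives (i). The first expression decreases in $\beta(u)$ and the second increases, so Theorem 3 also gives (ii).

For (iii), $J$ is regularly varying. It decays polynomially because $f_0\in H^{\beta_1}$, so $\beta>0$. The function $V/J$ is increasing and regularly varying with positive index. By (19), the ratio of any two values of $u$ in $\Lambda(\delta_n)$ therefore tends to one. Hence $\|a_\lambda-a_{\lambda'}\|=o(\varepsilon)$ on this set. By Theorem 2(ii), $r_\gamma^2/d_H^2(\hat p,f_0)\to\beta/\alpha$ in probability for both methods, which proves (iii). ∎
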